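# Floer simple surgeries and null-homologous Floer simple knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of the set of Floer simple surgeries on a knot in an arbitrary homology sphere and prove a sharp genus bound for them. This corrects and extends a theorem of Eftekhary. We classify null-homologous Floer simple knots in all closed 3-manifolds. We also prove Sivek's conjecture on the next-to-top term of knot Floer homology in rational homology spheres.

## 1. Introduction

Coefficients are in 𝔽 = ℤ/2, and 3-manifolds are connected and oriented. Put $h(Y)=\dim\widehat{HF}(Y)$. A knot $K\subset Y$ is *Floer simple* if $\dim\widehat{HFK}(Y,K)=h(Y)$. For a knot $K$ in a homology sphere $X$ and coprime $p\ge1$, $q\in\mathbb Z$, let $K_{p/q}\subset X_{p/q}$ be the core of $p/q$ surgery.

### Previous results

**Surgeries.** Eftekhary [E1] states two theorems about a genus $g$ knot in a homology sphere $X$.

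- (a) If $K_n$ is Floer simple, then $n\ge 2g$.
- (b) If $X$ is an L-space and $n\ge2g$, then $K_n$ is Floer simple exactly when the complex of $K$ has staircase form. In that case $X_n$ is an L-space.

For related earlier results see Hedden [H1] and Rasmussen [Ra]. Rasmussen and Rasmussen [RR] later described all fillings that are L-spaces and have Floer simple core.

Statement (a) is false when $X$ is not required to be an L-space. Examples of the following kind are implicit in [Ra].

**Example.** Let $K$ be a regular fibre of $\Sigma(2,3,7)$, with the ambient orientation chosen so that the fibre slope is $+42$. Then $K_{42}$ is the connected sum of Heegaard cores in lens spaces of orders 2, 3 and 7, so it is Floer simple. The fibre surface of $K$ has Euler characteristic $42(-2+\frac12+\frac13+\frac17)=-43$. Hence $2g=44>42$.

**Null-homologous Floer simple knots.** These were classified in L-spaces [NW] and in $\#^kS^1\times S^2$ [N1, HW]. Chen [Ch], extending work of Ni, recently treated irreducible manifolds with nonzero Thurston norm. The case of integer homology spheres, which is (a) for $n=1$, is asserted in the preprint [E2]. We do not use that preprint.

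**The next-to-top term.** Sivek conjectured that $\dim\widehat{HFK}(K,g-1)\ge\dim\widehat{HFK}(K,g)$; see [BV]. This was known for fibred knots [BV] and some other families [N2, BW, Zh]. Even in $S^3$, it was open whether the left side is always nonzero.

### New results

Let $\mathcal R=\mathbb F[U,V]/(UV)$. A *staircase* is a free $\mathcal R$-complex on generators $x_0,\dots,x_{2m}$, $m\ge0$, with
$$\partial x_{2j}=0,\qquad \partial x_{2j-1}=U^{u_j}x_{2j-2}+V^{v_j}x_{2j},\qquad u_j,v_j>0.$$

**Theorem A.** *Let $K$ be a knot of genus $g\ge1$ in any integer homology sphere $X$. Let $\mathcal S=\{q/p: K_{p/q}\text{ is Floer simple}\}$.*

1. *$\mathcal S$ is the set of rational points of an open interval, possibly empty, that contains no integer. On $\mathcal S$ the ratio $h(X_{p/q})/p$ is a constant integer, equal to its minimum over all slopes. In particular $h(X_{p/q})\le p\,h(X)$ on $\mathcal S$.*
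2. *If $q/p\in\mathcal S$, then*
$$2|q|(2g-1)+2\ \le\ p\,h(X)+h(X_{p/q}).$$
*For every $g$, equality occurs with $h(X)$ arbitrarily large.*
3. *The following are equivalent:*
   - *$K_{p/q}$ is Floer simple for some rational $p/q>2g-1$;*
   - *$K_{p/q}$ is Floer simple for all rational $p/q>2g-1$;*
   - *the knot Floer complex of $K$ over $\mathcal R$ is homotopy equivalent to a direct sum of $h(X)$ staircases.*

   *When they hold, $h(X_{p/q})=p\,h(X)$ for all these slopes.*

For integer surgeries, (2) reads $4g\le n\,h(X)+h(X_n)$. When $h(X)=1$, Theorem A gives back (a) and (b).

The exclusion of $p=1$ in (1) has two much stronger forms. Let $B_g\subset\#^{2g}S^1\times S^2$ be the *Borromean knot*, the binding of the genus $g$ open book with identity monodromy. Thus $B_0$ is the unknot.

**Theorem B.** *A null-homologous knot $K$ in a closed 3-manifold $Y$ is Floer simple if and only if $(Y,K)\cong(\#^{2g}S^1\times S^2,B_g)\,\#\,Y'$ for some $g\ge0$ and some closed $Y'$, the sum being taken away from the knot.*

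**Theorem C.** *If $K$ is a null-homologous knot of genus $g\ge1$ in a rational homology sphere $Y$, then*
$$\dim\widehat{HFK}(Y,K,g-1)\ \ge\ \dim\widehat{HFK}(Y,K,g),$$
$$\dim\widehat{HFK}(Y,K)\ \ge\ h(Y)+2\dim\widehat{HFK}(Y,K,g).$$

Chen's preprint is used only in Step 2 of the proof of Theorem B, and only when $Y$ has nonzero Thurston norm.

### Sutured Floer homology

We use the following results.

**(S1)** [J] A taut balanced sutured manifold has $SFH\neq0$. Decomposing along a well-groomed surface without closed components gives the outer summand of $SFH$, compatibly with relative Spin$^c$ gradings. In particular, let $R$ be a connected Seifert surface of an $\ell$-component link. Then $\widehat{HFL}$ vanishes above Alexander grading $(\ell-\chi(R))/2$, and in that grading it is $SFH$ of the complement of $R$.

**(S2)** [N1, Theorem 1.1] The exterior algebra on $H_1(N,\partial N)/\mathrm{Tors}$ acts on $SFH(N)$ by operators $A_\zeta$. On the summand given by a well-groomed surface $S$, the operator $A_\zeta$ is the action of the image of $\zeta$ in $H_1(N,\partial N\cup S)$.

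**(S3)** [FJR] Let $N$ be irreducible with boundary a nonempty union of incompressible tori, with two sutures of slope $\nu_i$ on the $i$-th torus. The width of the support of $SFH(N)$ in the direction $\varphi\in H^1(N)$ is $x(\varphi)+\sum_i|\varphi(\nu_i)|$, where $x$ is the Thurston norm.

## 2. Proof of Theorem C

The fact that two saddle maps compose to multiplication by a variable is familiar from torsion-order bounds such as [JMZ]. We combine it with (S2).

Cut a minimal genus Seifert surface along a nonseparating arc. The result is a connected surface $R'$ with $\chi(R')=2-2g$. Its boundary is a two-component link $L$, obtained from $K$ by a band move. By (S1), $\widehat{HFL}(L)$ vanishes above Alexander grading $g$.

Work over $\mathbb F[U,V]$, summing over all Spin$^c$ structures. The bigradings $(\mathrm{gr}_w,\mathrm{gr}_z)$ of $U$ and $V$ are $(-2,0)$ and $(0,-2)$. The Alexander grading is $A=(\mathrm{gr}_w-\mathrm{gr}_z)/2$.

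Let $C$ and $D$ be the complexes of $K$ and $L$, with all $w$ basepoints weighted by $U$ and all $z$ basepoints by $V$. Take reduced models, so that the differentials vanish modulo $(U,V)$. A hat on a map denotes reduction modulo $(U,V)$.

**Lemma 2.1.** *There are chain maps $s,s':C\to D$ of Alexander degrees $0,1$ and $m,m':D\to C$ of Alexander degrees $-1,0$ such that*
$$ms\simeq U,\qquad m's'\simeq V,\qquad \hat s\,\hat m'=0\ \text{ on }\widehat{HFL}(L,g).$$

*Proof.* Put four basepoints on $K$. By the quasi-stabilization formula [Z1], the resulting complex is $C_4\simeq C[\frac12]\oplus C[-\frac12]$, where brackets shift $A$.

Take the standard Heegaard triple $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\boldsymbol\gamma)$ for the band move [Z1]. The pair $(\boldsymbol\alpha,\boldsymbol\beta)$ represents $K$, and $(\boldsymbol\alpha,\boldsymbol\gamma)$ represents $L$. For $i>0$, $\gamma_i$ is a small translate of $\beta_i$. On the sphere obtained by compressing these curves, $\beta_0$ and $\gamma_0$ meet twice. The four complementary bigons contain $w_1,z_1,w_2,z_2$ in cyclic order.

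The bigons cancel in pairs. So the homology of $(\boldsymbol\beta,\boldsymbol\gamma)$ is free, with highest generators $\xi_+$ and $\xi_-$ in bigradings $(0,-1)$ and $(-1,0)$. Let $\xi'_\pm$ be the corresponding classes for $(\boldsymbol\gamma,\boldsymbol\beta)$. Counting triangles with these classes gives maps
$$s_\pm:C_4\to D,\qquad m_\pm:D\to C_4 .$$

When $V=1$, the classes $\xi_+,\xi_+'$ become the top generators that define changes of Heegaard diagram. The same holds for $\xi_-,\xi'_-$ when $U=1$. Hence $s_+,m_+$ have bidegree $(0,-1)$ and $s_-,m_-$ have bidegree $(-1,0)$. Their Alexander degrees are $\pm\frac12$.

The homology of $(\boldsymbol\beta,\boldsymbol\beta)$ is free on generators in bigradings $(-j,-j)$, $j\ge0$, with a single generator $\Theta$ for $j=0$. The same is true for $(\boldsymbol\gamma,\boldsymbol\gamma)$.

The product $\xi_+\xi_+'$ has bigrading $(0,-2)$ and is nonzero at $V=1$. So it equals $V\Theta$. Likewise $\xi_-\xi'_-=U\Theta$. Associativity gives $m_+s_+\simeq V$ and $m_-s_-\simeq U$.

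The map $s_-m_+$ is multiplication by $\xi_+'\xi_-$, which has bigrading $(-1,-1)$. Modulo $(U,V)$, every class in this bigrading is $A_\zeta\Theta$ for a relative cycle $\zeta\subset\Sigma$ with ends at basepoints. Indeed, such cycles can be chosen dual to the curves $\gamma_i$. The homology action commutes with triangle maps, so $\hat s_-\hat m_+=A_\zeta$ on $\widehat{HFL}(L)$.

The group $H_1(Y,R')$ is finite, because $R'$ is connected and $Y$ is a rational homology sphere. By (S1) and (S2), $A_\zeta$ vanishes on $\widehat{HFL}(L,g)$.

Let $s,s'$ be the restrictions of $s_-,s_+$ to $C[\frac12]$. Let $m,m'$ be the projections of $m_-,m_+$ to that summand. The first two relations follow at once. The third follows because $\hat m_+$ sends grading $g$ to grading $g+\frac12$, where only $C[\frac12]$ has generators. ∎

Put $H_j=\widehat{HFK}(Y,K,j)$ and write the differential of $C$ as
$$\partial=U\Phi+V\Psi+(\text{terms of degree}\ge2).$$
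Then $\Phi$ raises $A$ by one, $\Psi$ lowers it by one, and $\Phi\Psi=\Psi\Phi$. We claim that, inside $H_g$,
$$\ker\Psi\ \subset\ \operatorname{im}\hat m'\ \subset\ \ker\hat s\ \subset\ \operatorname{im}\Phi. \tag{1}$$
The middle inclusion is part of Lemma 2.1.

For the first inclusion, set $U=0$ and $V^2=0$. An element $x\in H_g$ with $\Psi x=0$ is then a cycle. Since $s'x$ has grading $g+1$, it equals $Vy$ for some $y\in\widehat{HFL}(L,g)$. Thus $V\hat m'y$ is homologous to $Vx$. In grading $g+1$ the complex is $VH_g$ with zero differential. Hence $x=\hat m'y$.

For the last inclusion, set $V=0$. Every $x\in H_g$ is then a cycle, and $sx=\hat sx$ for grading reasons. If $\hat sx=0$, then $Ux$ is a boundary. In grading $g-1$ the complex is $H_{g-1}\oplus UH_g$ with differential $U\Phi$. Hence $x\in\operatorname{im}\Phi$.

Let $a$ be the rank of $\Psi:H_g\to H_{g-1}$ and $b$ the rank of $\Phi:H_{g-1}\to H_g$. By (1), $a+b\ge\dim H_g$. On $H_g$ we have $\Phi\Psi=\Psi\Phi=0$, so $\dim H_{g-1}\ge a+b$. This proves the first inequality.

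By conjugation symmetry, $\Psi:H_{1-g}\to H_{-g}$ has rank $b$. Since $g\ne1-g$, the total rank of $\Psi$ is at least $a+b$. But $\Psi$ is the first differential of the spectral sequence from $\widehat{HFK}(Y,K)$ to $\widehat{HF}(Y)$. This proves the second inequality. ∎

## 3. Proof of Theorem A

A Floer simple knot is always rationally null-homologous. Indeed, its two spectral sequences give $\dim\widehat{HF}(Y,\mathfrak s)=\dim\widehat{HF}(Y,\mathfrak s+PD[K])$ for all $\mathfrak s$, and $\widehat{HF}(Y)$ has finite nonempty support.

### Immersed curves

Let $M$ have torus boundary and rational longitude $\lambda$. Hanselman, Rasmussen and Watson [HRW1, HRW2] associate to $M$ a finite collection $\Gamma$ of essential, nonperipheral closed curves in $\partial M\setminus\{z\}$. We count each curve with the dimension of its local system. Lifts of $z$ are called *pegs*. We use these facts from their work.

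**(C1)** Each curve is homologous in $\partial M$ to a multiple of $\lambda$.

**(C2)** Let $e_\alpha$ be the straight arc of slope $\alpha$ from $z$ to itself, and let $\ell_\alpha$ be a parallel closed line. The core $K_\alpha\subset M(\alpha)$ has $\dim\widehat{HFK}=i(\Gamma,e_\alpha)$, where $i$ is minimal intersection number. For $\alpha\ne\lambda$, $h(M(\alpha))=i(\Gamma,\ell_\alpha)$. More generally, $h(M\cup M')=i(\Gamma,\Gamma')$ if no curve of $\Gamma$ has a common power with a curve of $\Gamma'$.

**(C3)** For a knot in a homology sphere, $\Gamma$ lifts to the cylinder $\mathbb R^2/\lambda$, with $\lambda$ horizontal and pegs at heights $\mathbb Z+\frac12$. Call the lifts of $e_\alpha$ *gates*. For $\alpha=p/q$, the Alexander grading of a generator is $1/p$ times the height of the midpoint of its gate. Its gradings $\mathrm{gr}_w$ and $\mathrm{gr}_z$ are the Maslov gradings of the adjacent intersections with $\ell_\alpha$, pushed to the two sides of $e_\alpha$. As usual, $\mathrm{gr}_w-\mathrm{gr}_z=2A$.

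Choose $\mu$ so that $\lambda,\mu$ is a basis of $H_1(\partial M)$.

**Lemma 3.1.** *Suppose some filling of $M$ has Floer simple core. There are finitely many integral vectors $a_j\lambda+b_j\mu$, with $\sum b_j=0$, such that for every slope $\alpha=p\mu+q\lambda$ with $p\ge 1$:*

- *$h(M(\alpha))=\sum_j|pa_j-qb_j|$;*
- *$K_\alpha$ is Floer simple if and only if $pa_j-qb_j>0$ for all $j$.*

*Proof.* Put $\Gamma$ in minimal position with $e_\alpha$. By (C1), every curve meets $e_\alpha$. Cutting along $e_\alpha$ gives an annulus with core $\ell_\alpha$.

If some arc of $\Gamma$ returns to the side where it started, then $i(\Gamma,\ell_\alpha)<i(\Gamma,e_\alpha)$. Otherwise each curve crosses $e_\alpha$ with constant sign, and the two numbers agree. So $K_\alpha$ is Floer simple exactly when every curve can be made transverse to all lines of slope $\alpha$. Call such a curve *$\alpha$-monotone*.

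An $\alpha$-monotone curve lifts to a path in the plane through a periodic sequence of gates. Take the shortest periodic path through the closures of these gates. It is either a polygon with vertices at pegs or a straight line of slope $\lambda$. In both cases its edges cross the lines of slope $\alpha$ in a single direction.

This path is the geodesic representative of the curve, called a singular peg-board diagram in [HRW1]. It is unique up to translation of straight lines, so it does not depend on $\alpha$.

Orient each curve as a positive multiple of $\lambda$. List the edge vectors of one period, with multiplicities. A straight line contributes its homology class. We have shown that Floer simplicity implies the stated inequalities. Conversely, if the inequalities hold, a small push-off of each polygon from the pegs is $\alpha$-monotone.

The formula for $h$ follows from (C2), since transverse geodesics intersect minimally. ∎

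### Part (1)

Assume $\mathcal S\neq\emptyset$. By Lemma 3.1,
$$\mathcal S=\{t\in\mathbb Q: a_j-tb_j>0\text{ for all }j\},$$
which is an open interval. Also
$$h(X_{p/q})/p=\sum_j|a_j-(q/p)b_j|\ \ge\ \sum_j a_j,$$
with equality on $\mathcal S$. Finally, $K_{1/q}$ is a genus $g$ knot in a homology sphere, so it is not Floer simple by Theorem C.

### Part (2)

Let $q/p\in\mathcal S$. We first show that
$$\sum_{b_j>0}b_j\ \ge\ 2g-1. \tag{2}$$

List the generators $x_i$ of $\widehat{HFK}(K_{p/q})$ in cyclic order along one curve. Between consecutive generators there is exactly one intersection with $\ell_{p/q}$. By (C3), after possibly reversing the order, $\mathrm{gr}_z(x_i)=\mathrm{gr}_w(x_{i+1})$. Hence $\sum_i A(x_i)=0$.

So the gates crossed by each curve have mean height zero. By symmetry, the same is true of the horizontal line at height zero.

Since $\widehat{HFK}(K,g)\neq0$, some curve essentially crosses the meridional gate at height $g$. Its geodesic reaches height $g-\frac12$, and it is not homotopic to a multiple of that horizontal line.

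Suppose this geodesic never went below height zero. Then each of its $p/q$-gates would be at or above the corresponding gate of the horizontal line, and at least one would be strictly above. This contradicts mean height zero. So it has a vertex at height at most $-\frac12$.

In the same way, some curve reaches both $-g+\frac12$ and $\frac12$. If these two curves coincide, its total rise is at least $2g-1$. Otherwise each has total rise at least $g$. This proves (2).

For $q>0$ we obtain
$$1\le\sum_{b_j>0}(pa_j-qb_j)\le p\sum_j\max(a_j,0)-q(2g-1).$$
Since $\sum|a_j|=h(X)$ and $p\sum a_j=h(X_{p/q})$, this is the required inequality. For $q<0$, use the edges with $b_j<0$.

For sharpness, let $X$ be $-1/k$ surgery on $T_{2,2g+1}$, with $k\ge1$, and let $K$ be the core. The standard rank formula gives $h(X)=1+2k(2g-1)$. Take $p=2g$ and $q=1+2gk$. This filling is $2g$ surgery on $T_{2,2g+1}$, an L-space with Floer simple core [H1, Ra]. Both sides of the inequality equal $4g+4gk(2g-1)$.

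### Part (3)

The curves miss the meridional gates at heights $s$ with $|s|>g$. So their geodesics lie between heights $-g$ and $g$, and $|b_j|\le2g-1$.

Suppose $t\in\mathcal S$ and $0<t<1/(2g-1)$. Then $a_j>tb_j>-1$. So either $a_j\ge1$, or $a_j=0$ and $b_j<0$. It follows that every rational $t$ in this range belongs to $\mathcal S$, and that $\sum a_j=h(X)$. This proves the equivalence of the first two conditions and the rank formula.

Let $C$ now be the reduced complex of $K$ over $\mathcal R$. For $n\gg0$, the Spin$^c$ summands of $\widehat{CF}(X_n)$ are the Alexander-graded summands of $C$. The filtration induced by $K_n$ is the two-step filtration $UC\subset C$ ([H2, Theorem 4.1]; see [HL] for general ambient manifolds).

Hence $K_n$ is Floer simple exactly when $H_*(C)\to H_*(C/U)$ is onto. This holds for a sum of staircases.

Conversely, suppose the map is onto. By symmetry, so is $H_*(C)\to H_*(C/V)$. The classification of complexes over $\mathcal R$ [KWZ, P] splits $C$ into open chains and closed chains, the latter with local systems. Along each chain, arrows labelled by powers of $U$ alternate with arrows labelled by powers of $V$.

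A generator that is the source of a $U$-arrow but not of a $V$-arrow gives a class in $H_*(C/U)$ that does not lift. The same holds with $U$ and $V$ exchanged. So every source of an arrow is the source of arrows of both types.

The Alexander grading is then strictly monotone along each chain. Thus there are no closed chains, and every open chain is a staircase. Setting $U=0$ and $V=1$ shows that there are $h(X)$ of them. ∎

## 4. Proof of Theorem B

### Two lemmas

**Lemma 4.1.** *Let $c$ be a framed knot in a closed manifold $Y$, and let $Y_k$ denote $k$ surgery on $c$.*

1. *If $\Omega'$ is a product, possibly empty, of actions of curves disjoint from $c$, then the rank of $A_c\Omega'$ on $\widehat{HF}(Y)$ is at most the rank of $\Omega'$ on $\widehat{HF}(Y_k)$.*
2. *If $\operatorname{rk}A_c\ge h(Y_0)$, then $h(Y_1)=h(Y_{-1})=h(Y)-h(Y_0)$.*

*Proof.* Let $F:\widehat{HF}(Y)\to\widehat{HF}(Y_k)$ be the 2-handle map, and let $F'$ be the 2-handle map that undoes the surgery. In the genus one model, the product of the two generators defining these maps is the lower generator $A_c\Theta$. Associativity gives the standard relation $F'F=A_c$. So $A_c\Omega'=F'\Omega'F$, which proves (1).

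In (2), take $k=0$. Then $F$ is onto and $F'$ is injective. Apply the exact triangles for $(Y,Y_0,Y_1)$ and $(Y,Y_{-1},Y_0)$. ∎

The next lemma uses a double curve sum, in the manner of [N3] and [Ag].

**Lemma 4.2.** *Let $N$ be irreducible, with boundary consisting of incompressible tori $T_0,\dots,T_g$, $g\ge1$. Let $\sigma\in H^1(N)$ be dual to a surface whose boundary is one essential curve $\delta_i$ on each $T_i$.*

*Suppose $\varphi_1,\dots,\varphi_g\in H^1(N)$ satisfy $\varphi_i(\delta_i)=1$ and $\varphi_i(\delta_j)=0$ for $j\notin\{0,i\}$. Put $\varphi=\sum\varphi_i$. If*
$$x(k\sigma+\varphi)+x(k\sigma-\varphi)\le2k(g-1)$$
*for some $k\ge1$, then $N$ fibres over $S^1$ with a planar fibre bounded by $\delta_0,\dots,\delta_g$.*

*Proof.* Choose incompressible norm-minimizing surfaces $S_\pm$ dual to $k\sigma\pm\varphi$. Take them without spheres or discs, and with coherently oriented boundary on each torus. Arrange that their boundaries meet minimally and that all circles of intersection are essential.

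Let $H$ be their oriented sum. It has no sphere components, and $\chi(H)\ge-2k(g-1)$. Its boundary on $T_i$ is $2k$ coherent copies of $\delta_i$.

Evaluating the classes $\varphi_i$ shows that a component of $H$ has the same number $m$ of boundary circles on every torus. If $m\ge1$, its Euler characteristic is at most
$$2-m(g+1)\le-m(g-1).$$
Closed components have $\chi\le0$. So equality holds throughout, and each component with boundary is planar with $m=1$. Let $H_0$ be the union of these components. Then $\varphi$ is nonzero on every homotopically essential simple closed curve in $H_0$.

Let $G$ be $N$ cut along $S_+\cup S_-$. The class $\varphi$ vanishes on loops in $G$, because $2\varphi$ is dual to $[S_+]-[S_-]$. The manifold $N$ cut along $H$ is obtained from $G$ by gluing along a product disc for each arc of $S_+\cap S_-$ and a product annulus for each circle.

It follows that $H_0$ contains no circle seam. It also follows that the horizontal boundary pieces of $G$ lying in $H_0$ are discs.

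So a component of $G$ adjacent to $H_0$ has a boundary sphere with one suture. By irreducibility of $N$ and incompressibility of $S_\pm$, that component is $D^2\times I$. Gluing these balls along the product discs shows that every region adjacent to $H_0$ is a product with both ends in $H_0$. Since $N$ is connected, these products fill $N$. ∎

### The proof

The knot $B_g$ has $\dim\widehat{HFK}=2^{2g}$, so the knots listed in the theorem are Floer simple.

Conversely, let $K$ be null-homologous and Floer simple. By the Künneth formula we may split off $Y'$ and assume that the exterior $M$ is irreducible. Let $R$ have minimal genus $g$ among all Seifert surfaces. We may assume $g\ge1$. By (S1),
$$d:=\dim\widehat{HFK}(Y,K,[R],g)>0 .$$
Let $\Omega$ be the product of the actions on $\widehat{HF}(Y)$ of the $2g$ elements of a basis of $H_1(R)$.

**Step 1. $\Omega$ has rank $d$.**

Push $R$ minus a disc into $Y\times I$, as a cobordism from $K$ to an unknot. Decorate it so that the $z$ region is a strip and the $w$ region has genus $g$. Let $F$ be Zemke's cobordism map over $\mathcal R$. It has Alexander degree $-g$ [Z2, Theorem 1.4].

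By [Z1, Theorem C], the reductions of $F$ at $U=1$ and at $V=1$ are the graph cobordism maps of spines of the $z$ and $w$ regions. These graph maps are computed in [Z2, Proposition 9.7]. Up to moving the basepoint, they are the identity and $\prod_i(U+A_{a_i}A_{b_i})$, where $a_i,b_i$ is a symplectic basis of $H_1(R)$.

Since $K$ is Floer simple, its reduced complex over $\mathcal R$ has zero differential. So does the complex $\widehat{HF}(Y)\otimes\mathcal R$ of the unknot. By the degree formula, $F(x)=U^{g-A(x)}F_0(x)$ for a linear map $F_0:\widehat{HFK}(Y,K)\to\widehat{HF}(Y)$.

Setting $(U,V)=(1,0)$ shows that $F_0$ is an isomorphism. Setting $(U,V)=(0,1)$ then shows that $\operatorname{rk}\Omega=d$.

In particular $\Omega\neq0$, so $H_1(R;\mathbb Q)\to H_1(Y;\mathbb Q)$ is injective. Dually, intersections of $R$ with closed surfaces in $M$ span $H_1(R;\mathbb Q)$.

**Step 2. $H_2(M)$ is generated by incompressible tori.**

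We first find a filling $M(\alpha)$ with Floer simple core and zero Thurston norm. If $Y$ has zero norm, use $Y$.

Otherwise, Lemma 3.1 gives infinitely many fillings with Floer simple core. Only finitely many fillings are reducible [GL], so choose an irreducible one. Chen [Ch, Theorem 1.1] proves that a rationally null-homologous Floer simple knot in a closed irreducible manifold with nonzero Thurston norm is the unknot. As $\partial M$ is incompressible, $M(\alpha)$ has zero norm.

By the adjunction inequality, $\widehat{HF}(M(\alpha))$ is supported in torsion Spin$^c$ structures. By Floer simplicity, so is $\widehat{HFK}(K_\alpha)$. Its support therefore has width zero in every direction coming from $H_2(M)$. By (S3), these classes have zero Thurston norm in $M$, which proves the claim.

**Step 3. There are disjoint submanifolds $P_i=\Sigma_i\times S^1\subset M$, $1\le i\le g$, where $\Sigma_i=R\cap P_i$ is a once-punctured torus.**

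Make $R$ meet the JSJ tori minimally, and make it horizontal or vertical in each Seifert piece. Every incompressible torus is parallel to a JSJ or boundary torus, or is isotopic to a vertical torus in a Seifert piece. By Steps 1 and 2, their intersections with $R$ span $H_1(R;\mathbb Q)$.

These intersections can be made disjoint from the curves where $R$ meets the JSJ tori. So all of those curves separate $R$. Consequently
$$H_1(R;\mathbb Q)=\bigoplus_E H_1(\hat R_E;\mathbb Q),$$
where $E$ runs over the pieces and $\hat R_E$ is $R\cap E$ with its boundary capped off. Each summand is spanned by intersections with tori in $E$.

Suppose a summand is nonzero. Then $E$ is Seifert fibred and $R\cap E$ is horizontal. The intersection number of two spanning classes is a multiple of $R\cdot f$, where $f$ is the fibre. So $R\cdot f\ne0$, and the base is orientable. Let $g_E$ be its genus.

The spanning classes are transfers from the capped base, so $\hat R_E$ has total genus at most $g_E$. But each component of $\hat R_E$ is a branched cover of the capped base. By Riemann–Hurwitz, $\hat R_E$ is connected, and the cover either has degree one or is an unbranched cover of tori.

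Suppose the degree exceeds one. Let $c_0$ be the boundary circle of $R\cap E$ that faces $\partial R$. There is another boundary circle $c_1$ on the same torus. These circles bound subsurfaces $R_0\supset R_1$ of $R$, with $g(R_1)<g(R_0)$.

Replace $R_0$ by $R_1$ together with an annulus in that torus. This gives a singular Seifert surface of genus less than $g$. That contradicts the equality of the singular and embedded Thurston norms [Ga, Corollary 6.18].

So the degree is one, and $E=(R\cap E)\times S^1$. Choosing disjoint punctured tori in these surfaces gives the $P_i$.

**Step 4. Replacing the $P_i$ by solid tori gives Floer simple cores.**

Identify $P_i$ with the exterior of one Borromean ring after 0-surgery on the other two. The fibre $f_i$ is its meridian and $\delta_i=\partial\Sigma_i$ is its longitude. Let $a_i,b_i$ be meridians of the other two rings. They represent a basis of $H_1(\Sigma_i)$.

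Surgery on $(a_i,b_i)$ changes $P_i$ as follows.

| Coefficients | Result |
|---|---|
| $(0,0)$ or $(\pm1,0)$ | a solid torus with meridian $\delta_i$ |
| $(0,\infty)$ | that solid torus $\#\,S^1\times S^2$ |
| $(1,1)$ and $(-1,-1)$ | the two trefoil exteriors |
| $(1,-1)$ | the figure-eight exterior |

Let $W$ be obtained from $Y$ by $(0,0)$ surgery in every $P_i$. Let $J_i\subset W$ be the core of the $i$-th solid torus. Step 1 and Lemma 4.1(1) give $h(W)\ge d$.

Put $N=M\setminus\bigcup\operatorname{int}P_i$ and $S=R\cap N$. The surface $S$ is planar, with boundary $\delta_0=\partial R,\delta_1,\dots,\delta_g$. Let $Z$ be the sutured manifold obtained by cutting $N$ along $S$.

The complement of $R$ is $Z\cup\bigcup(\Sigma_i\times I)$. Decompose it along a nonseparating product annulus in each $\Sigma_i\times I$. The result is $Z$ with thickened pairs of pants attached along sutures, and it has the same Floer complex as $Z$. So (S1) gives $\dim SFH(Z)\le d$.

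Attaching 2-handles to $Z$ along the sutures $\delta_j$, $j\notin\{0,i\}$, gives the exterior of $J_i$ with two meridional sutures. On a Heegaard diagram this fills in boundary circles. So there is a spectral sequence from $SFH(Z)$ to $\widehat{HFK}(W,J_i)$. Therefore
$$d\ \ge\ \dim SFH(Z)\ \ge\ \dim\widehat{HFK}(W,J_i)\ \ge\ h(W)\ \ge\ d. \tag{3}$$
All of these are equalities. In particular, $J_i$ is Floer simple.

**Step 5. Each $J_i$ is an unknot.**

Fix $i$ and drop it from the notation. Let $Q$ be the exterior of $J$. Let $h(k,l)$ be the value of $h$ on $(k,l)$ surgery on $(a,b)$ in $Q\cup P$. By (3), $h(0,\infty)=2d$ and $h(\pm1,0)=d$.

Lemma 4.1(1) shows that $A_aA_b$ has rank at least $d$ on $\widehat{HF}(Q\cup P)$. The operator $A_b$ preserves $\operatorname{im}A_a$ and has square zero. So $\operatorname{rk}A_a\ge2d$, and Lemma 4.1(2) gives
$$h(\pm1,\infty)=h(\infty,\infty)-2d .$$
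After $\pm1$ surgery on $a$, the operator $A_b$ has rank at least $d$, again by Lemma 4.1(1). Applying Lemma 4.1(2) once more gives
$$h(1,1)=h(-1,-1)=h(1,-1). \tag{4}$$

We compute these numbers with (C2), in the cylinder where $\delta$ is horizontal and $f$ is vertical. Since $J$ is Floer simple, the curves of $Q$ are $\delta$-monotone. Their preimage consists of strands running from the bottom of the cylinder to the top.

Straighten the strands so that they pass through the midpoints of the horizontal gates. Let $k_j\in\mathbb Z$ be their horizontal displacements between heights $-\frac12$ and $\frac12$. Every arc of the curves of $Q$, cut along $e_\delta$, occurs in this list.

The curves of the three knot exteriors are standard [HRW1, HRW2]. Each trefoil curve has one vertical edge and one edge of slope $\pm1$, joining pegs at heights $\pm\frac12$. So the two trefoil pairings are at most
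$$\sum_j(|k_j|+|k_j-1|)\qquad\text{and}\qquad\sum_j(|k_j|+|k_j+1|).$$

The figure-eight invariant is a horizontal circle together with a figure-eight curve around two vertically adjacent pegs. In the plane, the $j$-th strand separates $|k_j|$ of these pairs of pegs. So this pairing is at least $\sum_j(2|k_j|+1)$.

By (4), every $k_j$ is both $\le0$ and $\ge0$. Thus the curves of $Q$ miss $e_f$, and $SFH$ of $Q$ with two sutures of slope $f$ vanishes. By (S1) and the Künneth formula, $f$ bounds a disc in $Q$. Since $f$ is a longitude of $J$, the knot $J$ is trivial.

**Step 6. $K$ is fibred.**

The manifold $N$ is irreducible with incompressible boundary, since the tori $\partial P_i$ are incompressible in $M$. Let $\varphi_i\in H^1(N)$ be given by intersection with a disc bounded by $J_i$. With suitable signs, these classes take the values on the $\delta_j$ required in Lemma 4.2.

The spectral sequence from $SFH(Z)$ to $\widehat{HFK}(W,J_i)$ preserves the relative grading defined by $\varphi_i$. It collapses by (3), and its target lies in a single grading by Step 5. So $\varphi=\sum\varphi_i$ is constant on the support of $SFH(Z)$.

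Give $N$ meridional sutures on $\partial M$ and sutures of slope $f_i$ on $\partial P_i$. Let $\sigma$ be dual to $S$. By (S1), the support of $SFH(Z)$ maps onto one of the two $\sigma$-extremal faces of the support of $SFH(N)$. So $\varphi$ is constant on that face. By conjugation symmetry it is also constant on the opposite face.

Hence, for large $k$, the widths in the directions $k\sigma+\varphi$ and $k\sigma-\varphi$ add up to $2k$ times the width in the direction $\sigma$. The suture terms in (S3) satisfy the same identity, because $\sigma$ takes the value $\pm1$ on each suture. Therefore
$$x(k\sigma+\varphi)+x(k\sigma-\varphi)=2k\,x(\sigma)\le2k(g-1).$$
By Lemma 4.2, $N$ fibres. The fibration extends over the $P_i$, so $K$ is fibred of genus $g$.

**Step 7. The monodromy is the identity.**

We argue as in [HW]. Since $K$ is Floer simple, the generator in the lowest Alexander grading survives to $\widehat{HF}$ for both orientations of $Y$. So the open books with monodromies $\phi$ and $\phi^{-1}$ both have nonzero contact invariant, and both support tight contact structures [OS].

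By [HKM], both $\phi$ and $\phi^{-1}$ are right-veering. Thus $\phi$ fixes every arc up to isotopy, so $\phi$ is the identity and $K=B_g$. ∎
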